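\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H^{n-1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{\bf Entire minimizers of Allen--Cahn systems without symmetry, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

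\begin{abstract}
We consider Allen--Cahn systems on $\R^n$ whose potential has $n+1$ wells and behaves like $|u-a|^\alpha$ near them, $0\le\alpha\le2$. No symmetry is assumed. We prove that an entire minimizer asymptotic to a simplicial cone exists if and only if the surface tensions are the edge lengths of a nondegenerate simplex. The cone is approached at an algebraic rate, and for $\alpha<2$ each phase has a dead core that asymptotically fills its sector. For the characteristic potential ($\alpha=0$) we treat every finite set of wells, and the diffuse interface has an explicit bounded width.
\end{abstract}

\section{Introduction and Main Results}

Let $W:\R^m\to[0,\infty)$ vanish exactly on a finite set $A=\{a_1,\dots,a_N\}$ of wells, or phases, and set
\begin{equation}
J(u,\Omega)=\int_\Omega e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2+W(u),\qquad u:\R^n\to\R^m .
\end{equation}
We look for minimizers on all of $\R^n$ in which the phases coexist. If $W$ is sub-quadratic at the wells, such a map can be identically equal to a well on an open set, a \emph{dead core}, bounded by a free boundary.

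For smooth $W$ the first solutions of this kind were equivariant under a reflection group \cite{BGS,GS,AFS}. Alikakos, Gazoulis and Zarnescu \cite[Theorem 1]{AGZ} extended the construction to potentials of order $|u-a|^\alpha$, $0<\alpha<2$. Their solution minimizes in the equivariant class, and equals $a_i$ at distance at least $d_0$ inside the cone assigned to $a_i$. They left open the corresponding statement for $\alpha=0$, and the existence of minimizers with three or more phases in the absence of symmetry. The size of the diffuse interface was studied further in \cite{AGeZ}.

Symmetry has since been removed for smooth potentials in the plane. Triple junctions were constructed by Alikakos and Geng \cite{AG} and by Sandier and Sternberg \cite{SS}. Geng proved that their blow-down is unique \cite{G1} and described them more finely \cite{G2,G3}. Alikakos, Fusco and Geng \cite{AFG} recently constructed planar four-junctions, and name junctions in three dimensions as a further goal. To our knowledge, for $n\ge3$ no minimizer with an $(n+1)$-fold junction was known for a general class of potentials, smooth or not.

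Our hypotheses are the following.

\medskip\noindent
\textbf{(H1)} $W$ is locally bounded, and continuous outside $A$. There are $\alpha\in[0,2]$ and $c_0,\rho_0>0$ such that, for $a\in A$ and $|\xi|=1$, the function $t\mapsto W(a+t\xi)$ is nondecreasing and at least $c_0t^\alpha$ on $(0,\rho_0]$.

\medskip\noindent
\textbf{(H2)} There is $M>\max|a_i|$ such that $W(sz)\ge W(z)$ for $|z|=M$, $s\ge1$.

\medskip
Hypothesis (H1) allows the sub-quadratic wells of \cite{AGZ}, smooth nondegenerate wells, and $W=\chi_{A^c}$. Hypothesis (H2) provides an $L^\infty$ bound.

\begin{definition}\label{def}
A map $u\in W^{1,2}_{loc}\cap L^\infty(\mathcal O;\R^m)$ is a \emph{minimizer} in $\mathcal O$ if $J(u,\Omega)\le J(u+v,\Omega)$ for every open $\Omega\Subset\mathcal O$ and every $v\in W^{1,2}_0\cap L^\infty(\Omega;\R^m)$. It is \emph{entire} if $\mathcal O=\R^n$.
\end{definition}

Let $d_W(z,z')$ be the infimum of $\int\sqrt{2W(\Gamma)}\,|\Gamma'|$ over Lipschitz curves from $z$ to $z'$. The \emph{surface tensions} are $\sigma_{ij}=d_W(a_i,a_j)$. A \emph{simplicial fan} is the family of open cones over the facets of an $n$-simplex that contains the origin in its interior. In place of symmetry we use:

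\medskip\noindent
\textbf{(H3)} $N=n+1$, and $\sigma_{ij}=|p_i-p_j|$ for some affinely independent $p_1,\dots,p_N\in\R^n$.

\medskip
These points determine a simplicial fan and a limiting map,
\begin{equation}\label{fan}
D_i=\{x:(p_i-p_j)\cdot x>0\ \text{ for all } j\ne i\},\qquad u_0=\sum_i a_i\chi_{D_i}.
\end{equation}

\begin{theorem}\label{T1}
($0\le\alpha\le2$) Let $n\ge2$, $N=n+1$, and assume (H1), (H2).

1. If (H3) holds, there are an entire minimizer $u$ and constants $\beta,c,C>0$ such that
\begin{equation}\label{rate}
\int_{B_r}|u-u_0|\,dx\le Cr^{n-\beta},\qquad r\ge1,
\end{equation}
and, at every $x\in D_i$ with $d(x,\partial D_i)\ge C(1+|x|)^{1-\beta}$,
\begin{equation}\label{core}
u(x)=a_i\ \text{ if }\alpha<2,\qquad |u(x)-a_i|\le Ce^{-c\,d(x,\partial D_i)}\ \text{ if }\alpha=2 .
\end{equation}

2. Conversely, let $u$ be an entire minimizer such that $u(R_k\,\cdot)\to\sum a_i\chi_{D_i}$ in $L^1(B_1)$ for some $R_k\to\infty$ and some simplicial fan $(D_i)$. Then (H3) holds, the fan has the form \eqref{fan}, and $u$ satisfies \eqref{rate} and \eqref{core}. In particular its blow-down is unique.
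\end{theorem}

\begin{remark}
For $n=2$, (H3) is the strict triangle inequality. In every dimension it is an open condition on the tensions, and it holds when they are equal, for instance if $W=\prod|u-a_i|^\alpha$, $0<\alpha\le 2$, and the $a_i$ form a regular simplex. For $n=3$ the theorem gives a minimizing quadruple junction. It also shows that the hypothesis on the tensions is exactly the right one for simplicial junctions.
\end{remark}

For the characteristic potential the number and position of the wells are arbitrary.

\begin{theorem}\label{T2}
($\alpha=0$) Let $A\subset\R^n$ be a finite set contained in a closed ball of radius $R_A$, and let $W=\chi_{A^c}$. Given $c_1,\dots,c_N\in\R$, put
$D_i=\{x:a_i\cdot x+c_i>a_j\cdot x+c_j\text{ for all }j\ne i\}$.
There is a Lipschitz entire minimizer $u:\R^n\to\operatorname{conv}A$ such that:

1. $u(x)=a_i$ if $x\in D_i$ and $d(x,\partial D_i)\ge d_0:=nR_A/\sqrt2$.

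2. If $c_i=-K|a_i|^2$ with $K$ large, each of the $N$ phases has a dead core.

3. Let $G$ be a finite reflection group with fundamental region $F$, let $A=Ga_1$ with $a_1\in\overline F\setminus\{0\}$, and let $c_i=0$. Then $u(gx)=gu(x)$ for $g\in G$, $u(\overline F)\subset\overline F$ and $u(\overline{D_1})\subset\overline{D_1}$.
\end{theorem}

In part 3, $D_1$ is the cone $D$ of \cite{AGZ}. Thus parts 1 and 3 are the missing case $\alpha=0$ of \cite[Theorem 1]{AGZ}, for every group and with minimality under all perturbations. For $n=1$ and two wells the value of $d_0$ is exact.

\begin{remark}
Two limitations should be noted. The width in \eqref{core} grows, with a small exponent $\beta$ that we have not optimized, whereas the equivariant solutions have bounded width. We do not determine the optimal width for general $W$. Also, Theorem \ref{T1} concerns $N=n+1$ only, so it does not contain \cite[Theorem 1]{AGZ} for the other groups. Some restriction is unavoidable. For the group of the square with $\sigma_{13}<\sqrt2\,\sigma_{12}$, splitting the cross into two triple junctions lowers its cost (cf.\ \cite[Remark 1.1]{AFG}). By Lemma \ref{limit}(iii), no entire minimizer is then asymptotic to the cross.
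\end{remark}

Theorem \ref{T1} is proved by following the junction of a Dirichlet minimizer from large scales down to unit scale. A planar iteration of this type, based on slicing, appears in \cite{AFG}. Ours rests on three tools.

\medskip\noindent\underline{The Monotonicity Estimate}

\noindent The Modica inequality is not available for systems. Proposition \ref{mono} shows that minimizers nevertheless satisfy equipartition and the monotonicity formula, and are close to sharp partitions, up to errors that are a power of the scale. One ingredient is a diffuse form of Leonardi's infiltration lemma \cite{Le}. For other results on the discrepancy see \cite{Be,LT}.

\medskip\noindent\underline{The Flatness Estimate}

\noindent Proposition \ref{flat} is an improvement of flatness at the simplicial cone. It measures the excess by the paired calibration of Lawlor and Morgan \cite{LM} and needs no regularity theory. Regularity near the triple and tetrahedral cones is due to Taylor \cite{Ta}; see also \cite{CES}.

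\medskip\noindent\underline{The Spectral Gap}

\noindent The linearized problem is settled by a sharp Gaussian Poincar\'e inequality on the cone, Proposition \ref{gap}. For equal tensions it is an infinitesimal counterpart of the Gaussian multi-bubble theorem of Milman and Neeman \cite{MN}. We prove it by H\"ormander's $L^2$ method \cite{Ho}.

\medskip
Theorem \ref{T2} has an independent proof: $u$ is the gradient of the solution of an obstacle problem, and is calibrated by null Lagrangians. First-order reductions of this kind are known for special smooth potentials; see \cite{G3} and the physics literature cited there.

Section 2 contains the lemmas and Section 3 the proofs of the theorems. The spectral gap is proved in Appendix A.

\section{Basic Lemmas}

We assume (H1), (H2) and $n\ge2$, and all maps satisfy $|u|\le M$. For a minimizer with a larger bound only the constants change. Fix a small $\rho\le\rho_0/2$ such that the balls $\{|z-a_i|\le2\rho\}$ are disjoint and lie in $\{|z|<M\}$, and write $O_i=\{|u-a_i|<\rho\}$. We have $W(z)\ge c\,d(z,A)^2$ for $|z|\le M$. If $\pi$ is $1$-Lipschitz for $d_W$, then
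\begin{equation}\label{MM}
|\nabla\pi(u)|\le\sqrt{2W(u)}\,|\nabla u|\le e(u)\quad\text{a.e.}
\end{equation}
Similarly, $|\nabla\theta(u)|\le Ce(u)$ if $\theta$ is Lipschitz and constant near each well.

\subsection{Regularity and the Basic Estimate}

\begin{lemma}\label{glue}
Let $u$ be a minimizer near $\overline B_{s+1}$ and let $\tilde u\in W^{1,2}(B_{s+1})$. Let $Z$ be the set where $u$ and $\tilde u$ are not both within $\rho$ of the same well. Then
\[
J(u,B_{s+1})\le J(\tilde u,B_s)+C\int_{B_{s+1}\setminus B_s}\big(e(u)+e(\tilde u)+\chi_Z\big).
\]
\end{lemma}
\begin{proof}
Put $\Pi(a_i+t\xi)=a_i+2(t-\rho)^+\xi$ for $0\le t\le2\rho$, $|\xi|=1$, and $\Pi z=z$ elsewhere. By (H1), $W\le W(z)$ on the segment $[z,\Pi z]$, and $|z-\Pi z|^2\le CW(z)$. Divide the layer into three equal shells and interpolate linearly in $|x|$ from $\tilde u$ to $\Pi\tilde u$, then to $\Pi u$, then to $u$. Outside $Z$ we have $\Pi u=\Pi\tilde u\in A$, so this competitor has the stated energy.
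\end{proof}

\begin{lemma}\label{basic}
(i) A minimizer in $B_2$ is bounded in $W^{1,2}(B_1)\cap C^{1/2}(B_1)$ by a constant $C$.
(ii) A minimizer in $B_{2r}$, $r\ge1$, satisfies $J(u,B_r)\le Cr^{n-1}$.
(iii) A locally uniform limit of minimizers is a minimizer.
\end{lemma}
\begin{proof}
If $h$ is the harmonic replacement of $u$ in a ball of radius $s$, then $\int|\nabla(u-h)|^2\le Cs^n$, because $W$ is locally bounded. This gives (i), as in \cite[Lemma 2.1]{AGZ}. For (ii), use Lemma \ref{glue} with $\tilde u\equiv a_1$ and bound the layer by (i).

For (iii), let $u_k\to u$, and let $\tilde u=u$ outside a compact subset of $B_t$. Increase $t$ so that the weak limit of $|\nabla u_k|^2dx$ does not charge $\partial B_t$. Join $\tilde u$ linearly to $u_k$ across $B_{t+\delta}\setminus B_t$. The cost of this layer vanishes as $k\to\infty$ and then $\delta\to0$. Lower semicontinuity gives $J(u,B_t)\le J(\tilde u,B_t)$.
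\end{proof}

\subsection{The Dead Core estimate}

The first half of the next proof is the density argument of Caffarelli and C\'ordoba \cite{CC}; see \cite{AFS} for systems.

\begin{lemma}\label{dead}
There are $\eta,r_0>0$ with the following property. If $u$ is a minimizer in $B_{2r}$, $r\ge r_0$, and $|B_r\setminus O_i|\le\eta r^n$, then $|u(0)-a_i|\le Ce^{-cr}$. If $\alpha<2$, then $u(0)=a_i$.
\end{lemma}
\begin{proof}
Let $j(s)=J(u,B_s)$ and $Y(s)=j(s)+|B_s\setminus O_i|$. Lemma \ref{glue} with $\tilde u\equiv a_i$ gives $j(s+1)\le C(Y(s+1)-Y(s))$. Let $\theta=0$ near $a_i$ and $\theta=1$ where $|z-a_i|\ge\rho$. Sobolev's inequality for $\theta(u)$, cut off in $B_{s+1}\setminus B_s$, bounds $|B_s\setminus O_i|^{1-1/n}$ by the same quantity. Hence
\[
\min\{Y(s),Y(s)^{1-1/n}\}\le C\big(Y(s+1)-Y(s)\big).
\]
If $Y(r/2)\ge1$, then $Y^{1/n}$ gains a fixed amount at each unit step, so $Y(r)\ge cr^n$. This contradicts $Y(r)\le\eta r^n+Cr^{n-1}$ for small $\eta$ and large $r$. So $Y(r/2)<1$, and then $Y(3)\le Ce^{-cr}$. By H\"older continuity, $f=u-a_i$ satisfies $|f|\le Ce^{-cr}\le\rho$ in $B_2$.

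Let $\alpha<2$ and $1\le s<t\le2$. Comparison with $a_i+(1-\phi)f$, for a cutoff $\phi$, gives
\[
j(s)\le C(j(t)-j(s))+C(t-s)^{-2}\int_{B_t}|f|^2 .
\]
For some $q>2$ we have $\|f\|_{L^q(B_t)}^2\le Cj(t)$, and also $\int_{B_t\cap\{f\ne0\}}|f|^\alpha\le Cj(t)$. H\"older's inequality gives $\int_{B_t}|f|^2\le Cj(t)^{1+\kappa}$ with $\kappa>0$. Hole filling \cite[Lemma 6.1]{Gi} yields $j(s)\le C(t-s)^{-2}j(t)^{1+\kappa}$. Since $j(2)$ is small, $j(1+2^{-k})\to0$. Thus $u\equiv a_i$ in $B_1$.
\end{proof}

\subsection{The sharp interface limit}

\begin{lemma}\label{conn}
For large $L$ there is a Lipschitz map $U:\R\to\{|z|\le M\}$, equal to $a_i$ on $(-\infty,-L]$ and to $a_j$ on $[L,\infty)$, with $J(U,\R)\le\sigma_{ij}+CL^{-1/2}$.
\end{lemma}
\begin{proof}
By (H2) there is a curve in $\{|z|\le M\}$ from $a_i$ to $a_j$ of $d_W$-length at most $\sigma_{ij}+\delta$. For each well in turn, replace by a segment the arc between the first and last visits to its closed $\delta$-neighborhood. This costs at most $C\delta$. Outside these neighborhoods $\sqrt{2W}\ge c\delta$, so the Euclidean length is at most $C/\delta$. Traverse the curve with speed $\max\{\sqrt{2W},c\delta\}$. The time is at most $C\delta^{-2}$ and the energy at most $\sigma_{ij}+C\delta$.
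\end{proof}

For $w\in BV(\Omega;A)$ let $S_{ij}$ be the reduced interface between phases $i$ and $j$, and let $\cP(w,\Omega)=\sum_{i<j}\sigma_{ij}\cH(S_{ij}\cap\Omega)$. Parts (i) and (ii) below are Baldo's \cite{Ba}. We recall why they hold under (H1).

\begin{lemma}\label{limit}
Let $R_k\to\infty$.

(i) If $J(u_k,B_{R_k})\le CR_k^{n-1}$, a subsequence of $u_k(R_k\cdot)$ converges in $L^1(B_1)$ to some $w\in BV(B_1;A)$, and $\cP(w,\Omega)\le\liminf R_k^{1-n}J(u_k,R_k\Omega)$ for open $\Omega\subset B_1$.

(ii) If $w$ is polyhedral, there are $w_k$ with $w_k(R_k\cdot)\to w$ and $R_k^{1-n}J(w_k,R_kB)\to\cP(w,B)$ for all balls $B$.

(iii) Let $u_k$ be minimizers in $B_{R_k}$ with $u_k(R_k\cdot)\to w$ in $L^1(B_1)$, $w$ polyhedral. Then $w$ minimizes $\cP$ under polyhedral changes compactly supported in $B_1$, and $R_k^{1-n}J(u_k,R_kB)\to\cP(w,B)$ for all balls $B\Subset B_1$.
\end{lemma}
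\begin{proof}
(i) For bump functions $\theta$ at the wells, the rescalings of $\theta(u_k)$ are bounded in $BV$, and those of $d(u_k,A)$ tend to $0$ in $L^2$. This gives compactness. By \eqref{MM}, any limit of the rescaled energy measures dominates $|D\,d_W(a_i,w)|$, which equals $\sigma_{ij}\cH$ on $S_{ij}$. The $S_{ij}$ are disjoint, so the inequality follows.

(ii) Insert the profiles of Lemma \ref{conn} across the faces, outside a $CL$-neighborhood of the $(n-2)$-skeleton. Extend to this neighborhood as a Lipschitz map, at cost $C(L)R_k^{n-2}$. Then let $L\to\infty$ slowly.

(iii) Let $w'$ be polyhedral and equal to $w$ outside $B$. Apply Lemma \ref{glue} to $u_k$ and the maps $w_k'$ of (ii), averaging over unit layers within distance $\delta R_k$ outside $R_kB$. There $|Z|=o(R_k^n)$, so the mean cost of a layer is $o(R_k^{n-1})$. Letting $\delta\to0$ we get $\limsup R_k^{1-n}J(u_k,R_kB)\le\cP(w',B)$. Combine this with (i).
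\end{proof}

\subsection{The two-phase estimate}

For the rest of Section 2 we assume (H3). Fix $i\ne j$. Let $t_k$ be the distance from $p_i$ to the point of $[p_i,p_j]$ nearest to $p_k$. No other edge of the simplex is parallel to $[p_i,p_j]$, so $|t_k-t_l|<\sigma_{kl}$ for every other edge. Hence, if $\rho$ is small, the function equal to $0$ at $a_i$, to $\sigma_{ij}$ at $a_j$, and to $t_k$ on $\{|z-a_k|\le2\rho\}$ for $k\ne i,j$, is $1$-Lipschitz for $d_W$. Extend it to a $1$-Lipschitz function $\pi_{ij}:\R^m\to[0,\sigma_{ij}]$, and put
\[
\mathcal D_{ij}=e(u)-|\nabla\pi_{ij}(u)|\ge\Big(\tfrac{1}{\sqrt2}|\nabla u|-\sqrt{W(u)}\Big)^2,\qquad
\cV_{ij}(E)=|E\setminus(O_i\cup O_j)|.
\]

\begin{lemma}\label{two}
Let $u$ be a minimizer in $B_{4r}$, with $r$ large.

(i) For $r/2\le s<t\le r$, \ $\displaystyle\int_{B_s}\mathcal D_{ij}\le\frac{C}{t-s}\big(\cV_{ij}(B_t)+r^{n-1/8}\big)$.

(ii) There is $\eta>0$ such that $\cV_{ij}(B_r)\le\eta r^n$ implies $\cV_{ij}(B_{r/2})\le r^{n-1/8}$.
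\end{lemma}
\begin{proof}
(i) We may assume $t-s\ge2$. Let $f=\pi_{ij}(u)/\sigma_{ij}$, let $\bar f$ be its mollification at scale $\ell=r^{3/4}$, and let $\omega=(|\nabla\bar f|^2+r^{-9/4})^{1/2}$. Then $\omega\le Cr^{-3/4}$ and $|\nabla\omega|/\omega\le Cr^{-3/8}$. Take $U$ from Lemma \ref{conn} with $L=r^{1/4}$, and define
\[
\tilde u_b=U\big((\bar f-b)/\omega\big),\qquad b\in I=(r^{-1/8},1-r^{-1/8}).
\]
Where the argument of $U$ lies in $[-L,L]$, its gradient has norm at most $1+Cr^{-1/8}$. Integrating in $b$ at fixed $x$, we see that the mean of $e(\tilde u_b)$ over $I$ is at most $(1+Cr^{-1/8})\sigma_{ij}\omega$. So for $s'\le r$ the mean of $J(\tilde u_b,B_{s'})$ is at most
\[
\int_{B_{s'+\ell}}|\nabla\pi_{ij}(u)|+Cr^{n-9/8}.
\]
At points of $O_i$ where $\tilde u_b\ne a_i$ we have $\bar f\ge b-L\omega\ge\frac12r^{-1/8}$. On the other hand
\[
\int_{O_i\cap B_r}\bar f\le\int_{B_r}|\bar f-f|+C\int_{O_i\cap B_r}|u-a_i|\le C\ell r^{n-1}+Cr^{n-1/2}\le Cr^{n-1/4}.
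\]
The same holds for $O_j$ and $1-\bar f$. Thus the set $Z$ of Lemma \ref{glue} satisfies $|Z\cap B_t|\le\cV_{ij}(B_t)+Cr^{n-1/8}$. Apply that lemma at radius $s'$, and average over $b\in I$ and $s'\in(s,t-1)$. The mean of $J(u,B_{s'+\ell}\setminus B_{s'})$ is at most $C\ell r^{n-1}/(t-s)$, and (i) follows.

(ii) Let $0\le\theta\le1$ be Lipschitz, equal to $1$ within $\rho$ of the wells other than $a_i,a_j$, and supported within $2\rho$ of them. There $\pi_{ij}$ is locally constant, so $|\nabla\theta(u)|\le C\mathcal D_{ij}$. Moreover $\int_{B_s}\theta(u)\le\cV_{ij}(B_s)\le|B_s\cap\{\theta(u)=1\}|+Cr^{n-1}$. Put $y_k=r^{-n}\cV_{ij}(B_{(1+2^{-k})r/2})$. Sobolev's inequality on a ball and (i) give
\[
y_{k+1}\le C4^k(y_k+r^{-1/8})^{n/(n-1)}.
\]
If every $y_k$ exceeded $r^{-1/8}$, we would have $y_{k+1}\le C4^ky_k^{n/(n-1)}$. For small $y_0$ this forces $y_k\to0$, a contradiction.
\end{proof}

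\subsection{The Monotonicity Estimate}

A \emph{partition} is a $BV$ map $v$ with values in $\{p_1,\dots,p_N\}$. If we identify $p_i$ with $a_i$, then $|Dv|=\cP$. Given $u$, let $\bar v(x)=p_i$, where $i$ is the least index of a well nearest to $u(x)$.

\begin{proposition}\label{mono}
There is $\beta_0\in(0,\frac1{16}]$ such that every minimizer in $B_{8r}$, with $r$ large, has the following properties.

(i) $s^{1-n}J(u,B_s)\le r^{1-n}J(u,B_r)+Cs^{-\beta_0}$ for $1\le s\le r$.

(ii) There is a partition $v$ of $B_r$ with $|B_r\cap\{v\ne\bar v\}|\le Cr^{n-\beta_0}$ and
\[
|Dv|(B_s(y))\le J\big(u,B_{s+r^{15/16}}(y)\big)+Cr^{n-1-\beta_0}\quad\text{whenever }B_s(y)\subset B_r .
\]
\end{proposition}
\begin{proof}
\underline{Step 1} (Three phases rarely meet). Let $\ell=r^{15/16}$ and $m(x)=\ell^{-n}\min_{i\ne j}\cV_{ij}(B_\ell(x))$. We claim that, for some $\beta_1\in(0,\frac1{20}]$,
\begin{equation}\label{three}
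\int_{B_{2r}}m\le C\ell\,r^{n-1-\beta_1}.
\end{equation}
For $s\ge\ell$, let $\Phi(s)$ be the supremum of $\ell^{-1}s^{1-n}\int_{B_s}m$ over all minimizers in $B_{4s}$. Clearly $\Phi(s)\le Cs/\ell$.

Let $w\in BV(B_2;A)$. At $\cH$-almost every point the blow-up of $w$ takes at most two values. Call $B_t(x)$, with $x\in\overline B_1$ and $t\le1/4$, \emph{good} if $w$ takes at most two values in it outside a set of measure less than $\eta t^n/2$. The points of $\overline B_1$ that lie in no $B_{t/4}(x)$ with $B_t(x)$ good form a compact $\cH$-null set. So $\overline B_1$ is covered by finitely many such quarter balls, together with finitely many balls centered in $\overline B_1$ whose radii $t_b\le1/4$ satisfy $\sum t_b^{n-1}\le1/2$.

If $u(s\cdot)$ is close enough to $w$ in $L^1(B_2)$, the dilated good balls satisfy the hypothesis of Lemma \ref{two}(ii). The maps $w$ with $\cP(w,B_2)\le C$ form a compact set. By Lemmas \ref{basic} and \ref{limit}(i), finitely many coverings therefore serve for all minimizers and all large $s$. Let $4\vartheta$ be the least radius occurring in them. For $s\ge\ell/\vartheta$, each dilated quarter ball contributes at most $Cs^{n-1/8}$ to $\int m$. Hence
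\[
\Phi(s)\le\tfrac12\sup_{\vartheta s\le s'\le s/4}\Phi(s')+Cs^{7/8}/\ell .
\]
By induction, $\Phi(s)\le C(\ell/s)^\kappa+Cr^{7/8}/\ell$ for $\ell\le s\le2r$, where $\vartheta^\kappa=1/2$. This gives \eqref{three}.

\underline{Step 2} (Equipartition). Lemma \ref{two}(i) in $B_\ell(x)$, for the best pair $i,j$, gives
\[
\int_{B_{\ell/2}(x)}\Big(\tfrac1{\sqrt2}|\nabla u|-\sqrt W\Big)^2\le C\ell^{n-1}m(x)+C\ell^{n-9/8}.
\]
Integrate over $x\in B_{2r}$ and divide by $\ell^n$. Since $\ell^{-9/8}=r^{-1-7/128}$, the integral of the square over $B_r$ is at most $Cr^{n-1-\beta_1}$. By the Cauchy--Schwarz inequality,
\[
\int_{B_r}\big|W(u)-\tfrac12|\nabla u|^2\big|\le Cr^{n-1-\beta_0},\qquad\beta_0=\beta_1/2 .
\]
This holds with any $s\in[1,r]$ in place of $r$, trivially so for bounded $s$. Variations of the independent variable require no smoothness of $W$, and give the usual inequality
\[
\frac{d}{ds}\big(s^{1-n}J(u,B_s)\big)\ge s^{-n}\int_{B_s}\big(W(u)-\tfrac12|\nabla u|^2\big).
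\]
Integration proves (i).

\underline{Step 3} (The partition). Let $\ell'=\ell/(2\sqrt n)$ and $\tau=r^{-1/8}$. Consider the cubes $\hat Q=\ell'(k+[0,2]^n)$, $k\in\mathbb Z^n$, that meet $B_r$. For each, choose $i,j$ minimizing $\cV_{ij}(\hat Q)$. Since $\hat Q\subset\overline B_\ell(x)$ for $x\in\hat Q$, we have $\cV_{ij}(\hat Q)\le C\int_{\hat Q}m$. Let $Z_Q$ be the part of $\hat Q$ where $d(u,\{a_i,a_j\})\ge c\tau$, with $c$ small. Then
\[
\sum|Z_Q|\le C\int_{B_{2r}}m+C\tau^{-2}r^{n-1}\le C\ell\,r^{n-1-\beta_1}.
\]
By averaging, there is $y\in[0,\ell']^n$ for which the cubes $Q=y+\ell'(k+[0,1]^n)\subset\hat Q$ satisfy $\sum\cH(\partial Q\cap Z_Q)\le Cr^{n-1-\beta_1}$.

In $Q$, set $v=p_j$ where $\pi_{ij}(u)>b\,\sigma_{ij}$ and $v=p_i$ elsewhere. By the coarea formula and \eqref{MM}, we can choose $b\in(\tau,1-\tau)$ so that $|Dv|(\operatorname{int}Q)\le(1-2\tau)^{-1}J(u,Q)$. Outside $Z_Q$ we have $v=\bar v$. As $u$ is continuous, $v$ jumps across a common face of $Q$ and $Q'$ only on $Z_Q\cup Z_{Q'}$. Summing over the cubes proves (ii).
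\end{proof}

\subsection{The Flatness Estimate}

Let $\psi(x)=\max_i p_i\cdot x$ and $T=\nabla\psi$, so that $T=p_i$ in $D_i$. Write $\Sigma_{ij}=\overline{D_i}\cap\overline{D_j}$, $\Sigma=\bigcup\Sigma_{ij}$ and $\nu_{ij}=(p_i-p_j)/\sigma_{ij}$. Then $DT=\bn\otimes\bn\,\mu$, where $\mu=\sigma_{ij}\cH$ and $\bn=\nu_{ij}$ on $\Sigma_{ij}$, $i<j$. Put $\Theta=\mu(B_1)$. By the divergence theorem,
\begin{equation}\label{dens}
\mu(B_s(y))=\frac1s\int_{\partial B_s}T(y+x)\cdot x\le\frac1s\int_{\partial B_s}\psi=\Theta s^{n-1}.
\end{equation}
The inequality is strict if $|y|/s$ is small and nonzero, because then $y\cdot\nu_{ij}\ne0$ for some face.

For a partition $v$, let $\nu$ be the normal of $S_{ij}$ pointing into $E_i=\{v=p_i\}$. Define the \emph{excess} and the \emph{height} by
\[
\se=|Dv|-\dv v=\tfrac12\sum_{i<j}\sigma_{ij}|\nu-\nu_{ij}|^2\,\cH\llcorner S_{ij},\qquad
\sh=\psi-v\cdot x\ge0,
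\]
and set $H(v,r)=r^{-n-1}\int_{B_r}\sh$.

Suppose $|Dv|(B_s)\le\Theta s^{n-1}+\delta$ for all $s\le S$. Let $\zeta$ be radial, nonincreasing, Lipschitz and supported in $\overline B_S$, and write $\nabla\zeta=-\zeta_1x$. Integrating $\dv v$ and $\dv T=\mu$ by parts gives
\begin{equation}\label{weiss}
\int\zeta\,d\se=\int\zeta\,d(|Dv|-\mu)+\int\zeta_1\sh\le\delta\zeta(0)+\int\zeta_1\sh .
\end{equation}

The next two estimates hold for every measurable $v$ with values in $\{p_i\}$. If $g$ is a rigid motion with $|g(x)-x|\le\delta r$ on $B_r$, then
\begin{equation}\label{tri}
|B_r\cap\{v\ne T\}|\le Cr^nH(v,r)^{1/2},\qquad H(v\circ g,r)\le C\big(H(v,2r)+\delta^2\big).
\end{equation}
Both follow from $\sh\ge c\,d(x,\Sigma)$ on $\{v\ne T\}$. For the second, we may assume $\delta\le1$. The height of $v\circ g$ at $x$ vanishes if $v(gx)=T(x)$. Otherwise it is at most $\sh(gx)+C\delta r$, and $\sh(gx)\ge c\delta r$ unless $d(x,\Sigma)\le2\delta r$.

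Let $\gamma=e^{-|x|^2/2}$, and let $\|\cdot\|$ be the norm of $L^2(\gamma\mu)$. We write $(\curl w)_{ab}=\partial_aw_b-\partial_bw_a$ and $(V\wedge\bn)_{ab}=V_a\bn_b-V_b\bn_a$. A pair of functions $(h,V):\Sigma\to\R\times\R^n$ is \emph{admissible} if $\int_{B_s}(h^2+|V|^2)d\mu$ grows at most polynomially in $s$ and
\begin{equation}\label{curl}
\curl(h\bn\mu)=(V\wedge\bn)\,\mu\quad\text{in distributions on }\R^n .
\end{equation}

\begin{proposition}\label{gap}
If $(h,V)$ is admissible and $\int h\bn\,\gamma\,d\mu=0$, then $\|h\|\le\|V\|$. If equality holds, then $h=\bn\cdot\sB x$ for an antisymmetric matrix $\sB$.
\end{proposition}

The proof is in Appendix A. The next lemma produces the opposite inequality.

\begin{lemma}\label{lin}
Let $\eps_k\to0$, and let $v_k$ be partitions of balls exhausting $\R^n$. Assume that $|Dv_k|(B_s)\le\Theta s^{n-1}+o(\eps_k^2)$ uniformly for bounded $s$, and that $\limsup\eps_k^{-2}H(v_k,s)\le Ks$ for $s\ge1$. Then there is an admissible pair with $\|V\|\le\|h\|$ such that, along a subsequence and locally as measures,
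\begin{equation}\label{conv}
\eps_k^{-1}(v_k-T)\rightharpoonup h\bn\mu,\qquad \eps_k^{-2}\sh_k\rightharpoonup\tfrac12h^2\mu .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{weiss} with $\zeta=(4s^2-|x|^2)^+$, we have $\limsup\eps_k^{-2}\se_k(B_s)\le CKs^n$. In Steps 1 and 2 we work on bounded sets, let constants depend on them, and omit the index $k$.

\underline{Step 1} (Slicing). Fix $j$, and let $\tau_j$ satisfy $(p_j-p_i)\cdot\tau_j=1$ for all $i\ne j$. Every point is uniquely $x=z-t\tau_j$ with $z\in\partial D_j$, and $t=\max_{i\ne j}(p_i-p_j)\cdot x$. Thus $D_j=\{t<0\}$, and $dx=\sigma_{ij}^{-1}dt\,d\cH(z)$ for $z\in\Sigma_{ij}$. Let $\chi=\chi_{E_j}$. We have $\sh=t^+$ on $E_j$ and $\sh\ge|t|$ on $D_j\setminus E_j$. So
\begin{equation}\label{tt}
\int|t|\,|\chi-\chi_{D_j}|\le C\eps^2 .
\end{equation}
On $S_{jl}$ we have $D\chi=\nu\,\cH$. Moreover $\tau_j\cdot\nu_{jl}\ge c$, and $\tau\cdot\nu_{jl}\ge0$ for $\tau\in\overline{D_j}$. Put $\mathsf t=\sum_l|\nu-\nu_{jl}|\,\cH\llcorner S_{jl}$. Then
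\begin{equation}\label{onesided}
(\partial_t\chi)^+\le C\se,\qquad|D\chi|\le-C\partial_t\chi+C\se,\qquad\partial_\tau\chi\ge-|\tau|\,\mathsf t\quad(\tau\in\overline{D_j}).
\end{equation}
Multiply the second inequality by $(t^+)^2$ and a cutoff, and integrate by parts. By \eqref{tt} we get $\int(t^+)^2|D\chi|\le C\eps^2$. The Cauchy--Schwarz inequality now gives $\int d\mathsf t\le C\eps$ and $\int t^+d\mathsf t\le C\eps^2$.

\underline{Step 2} (Compactness of the heights). For $z\in\Sigma_{ij}$ and fixed large $S$, let
\[
q(z)=\eps^{-1}\int_{-S}^S(\chi-\chi_{D_j})\,dt,\qquad Q(z)=\eps^{-2}\int_0^St\chi\,dt .
\]
The inequality $(\int f)^2\le4\int|t|f$ for $0\le f\le1$, with \eqref{tt}, shows that $q$ is bounded in $L^2$. Also $Q$ is bounded in $L^1$.

The face $\Sigma_{ij}$ is an orthant in suitable linear coordinates, and its edge directions lie in $\overline{D_j}$. By Step 1, the partial derivatives of $q$ and $Q$ in these coordinates are bounded below by measures of bounded mass. Use $|\partial_aq|=\partial_aq+2(\partial_aq)^-$ and integrate against a cutoff. This bounds $q$ in $BV$ locally inside the face. It bounds $Q$ in $BV$ up to the boundary of the face, since $Q\ge0$ gives the boundary term a favorable sign. Along a subsequence, then, $q\to q_{ji}$ a.e.\ and in $L^1$, and $Q$ converges in $L^1$.

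By the first inequality in \eqref{onesided}, $\chi$ is nonincreasing in $t\in(-S,S)$ except for $z$ in a set of measure $O(\eps^2)$. For the remaining $z$ we have $\chi=\chi_{\{t<\eps q(z)\}}$, so $Q=\frac12(q^+)^2$. Hence $Q\to\frac12(q_{ji}^+)^2$ in $L^1$. As $Q$ is equi-integrable and $\eps q\to0$ in measure, the part of $\eps^{-2}t\chi$ in $\{t>\delta\}$ vanishes in the limit. By \eqref{tt}, so does the part of $\eps^{-1}(\chi-\chi_{D_j})$ in $\{|t|>\delta\}$. Therefore
\[
\frac{\chi_{E_j}-\chi_{D_j}}{\eps}\rightharpoonup\sum_{i\ne j}\frac{q_{ji}}{\sigma_{ij}}\cH\llcorner\Sigma_{ij},\qquad
\frac{\chi_{E_j}\sh}{\eps^2}\rightharpoonup\sum_{i\ne j}\frac{(q_{ji}^+)^2}{2\sigma_{ij}}\cH\llcorner\Sigma_{ij}.
\]
Summing the first relation over $j$ gives $q_{ij}=-q_{ji}$. So \eqref{conv} holds with $h=q_{ij}/\sigma_{ij}$ on $\Sigma_{ij}$, $i<j$.

\underline{Step 3} (The field $V$). Let $\mu^k_{ij}=\sigma_{ij}\cH\llcorner S^k_{ij}$. The measure $\sum\nu_{ij}\otimes\nu_{ij}\,\mu^k_{ij}$ differs from $Dv_k$ by $O(\eps_k)$ in mass, so it tends to $DT$. A quadratic form is determined by its values on the edges of a simplex, so the $n(n+1)/2$ matrices $\nu_{ij}\otimes\nu_{ij}$ are linearly independent. Hence $\mu_{ij}^k\rightharpoonup\mu\llcorner\Sigma_{ij}$. By the Cauchy--Schwarz inequality and the Riesz theorem, a subsequence of $\eps_k^{-1}(\nu-\nu_{ij})\mu^k_{ij}$ tends to $V\mu\llcorner\Sigma_{ij}$, where
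\[
\int\zeta|V|^2d\mu\le\liminf2\eps_k^{-2}\int\zeta\,d\se_k\quad\text{for }0\le\zeta\in C_c(\R^n).
\]
Since $\curl v_k=\sum(\nu-\nu_{ij})\wedge\nu_{ij}\,\mu_{ij}^k$ and $\curl T=0$, we obtain \eqref{curl}. The polynomial growth follows from the bounds on $\se_k$ and $\sh_k$. Finally, take $\zeta=(\gamma-e^{-S^2/2})^+$, for which $\zeta_1=\gamma\chi_{B_S}$. Then \eqref{weiss} and \eqref{conv} give $\int\zeta|V|^2d\mu\le\|h\|^2$. Let $S\to\infty$.
\end{proof}

\begin{proposition}\label{flat}
There is $C_1$ such that for every $K$ there is $\Lambda\ge C_1+2$ with the following property. Let $0<\eps\le1/\Lambda$, and let $v$ be a partition of $B_{2\Lambda}$ satisfying

(a) $|Dv|(B_s(y))\le\Theta s^{n-1}+\eps^2/\Lambda$ for $|y|\le1$, $0<s\le\Lambda$;

(b) $H(v,1)\le\eps^2$, and $H(v,s)\le Ks\eps^2$ for $1\le s\le\Lambda$.

\noindent Then there is a rigid motion $g$ with $|g(x)-x|\le C_1\eps(1+|x|)$ and $H(v\circ g,1)\le2^{-n-4}\eps^2$.
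\end{proposition}
\begin{proof}
Let $\mathcal N$ be the space of functions $\bn\cdot(\sB x+b)$ on $\Sigma$, with $\sB$ antisymmetric. If such a function vanishes, then $b\cdot\nu_{ij}=0$ and $\sB\nu_{ij}$ is parallel to $\nu_{ij}$ for all $i,j$, so $b=0$ and $\sB=0$. Choose $C_1$ so that $\int_{B_1}(\bn\cdot(\sB x+b))^2d\mu\le2$ implies $|\sB|+|b|\le C_1/2$.

Suppose the statement fails for some $K$, with counterexamples $v_k,\eps_k$ for $\Lambda=k$. Let $h$ be given by Lemma \ref{lin}, and choose $\sB,b$ so that $h'=h+\bn\cdot(\sB x+b)$ is orthogonal to $\mathcal N$ in $L^2(\gamma\mu)$. Put $g_k(x)=e^{\eps_k\sB}x+\eps_kb$. By (a) and \eqref{tri}, Lemma \ref{lin} also applies to $v_k\circ g_k$, with a larger $K$. The corresponding limit is $h'$, because $\eps_k^{-1}(T\circ g_k-T)\rightharpoonup DT\,(\sB x+b)$.

Equality must then hold in Proposition \ref{gap} for $h'$. So $h'\in\mathcal N$, and $h'=0$. By \eqref{conv}, $H(v_k\circ g_k,1)=o(\eps_k^2)$. Also $\int_{B_1}h^2d\mu\le2$ by (b), so $|\sB|+|b|\le C_1/2$. Thus $g_k$ satisfies the conclusion for large $k$, a contradiction.
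\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{T1}}

We assume (H3) in Steps 1--4.

\medskip\noindent\underline{Step 1} (Minimizers on balls).
Let $R_k\to\infty$, and let $w_k$ be given by Lemma \ref{limit}(ii) for $u_0$. Let $u_k$ minimize $J(\cdot,B_{R_k})$ with the boundary values of $w_k$. It exists because $W$ is lower semicontinuous, and by (H2) we can take $|u_k|\le M$. Extend $u_k$ by $w_k$.

By Lemma \ref{limit}(i), every limit of $u_k(R_k\cdot)$ corresponds to a partition $v$ with $v=T$ outside $B_1$ and $|Dv|(B_2)\le\mu(B_2)$. Since $\int_{B_2}\dv v=\mu(B_2)$, its excess vanishes. By \eqref{onesided}, $\chi_{E_j}$ is nondecreasing in every direction $\tau\in\Sigma_{ij}$. A ray in such a direction that starts in $D_i$ stays in $D_i$, and $\chi_{E_j}$ vanishes on it outside $B_1$. So $|E_j\cap D_i|=0$ for $i\ne j$, and
\begin{equation}\label{top}
u_k(R_k\cdot)\to u_0\quad\text{in }L^1(B_1).
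\end{equation}
In Steps 2--4 we use only \eqref{top} and the minimality of $u_k$ in $B_{R_k}$.

\medskip\noindent\underline{Step 2} (Following the junction).
Write $R=R_k$, and let $\bar v$ be associated with $u_k$. By \eqref{top}, Lemma \ref{limit}(iii), \eqref{dens} and Proposition \ref{mono}(i), there are $\delta_k\to0$ such that $H(\bar v,R)\le\delta_k$ and
\begin{equation}\label{upper}
J(u_k,B_s(y))\le(\Theta+\delta_k)s^{n-1}+Cs^{n-1-\beta_0}\quad\text{for }|y|\le R/2,\ 1\le s\le R/16 .
\end{equation}
Set $\beta'=\beta_0/4$ and $\eps_l=2^{-\beta'l}+\delta_k^{1/4}$. We claim that there is $l_0$ such that, for large $k$, there are rigid motions $g_l$, $2^{l_0}\le2^l\le R$, with
\begin{equation}\label{ind}
H(\bar v\circ g_l,2^l)\le2^{-n-3}\eps_l^2,\qquad|g_l(x)-g_{l+1}(x)|\le C_1\eps_l(2^l+|x|).
\end{equation}
We fix $K$ and $\Lambda=\Lambda(K)$ below, and then take $l_0$ and $k$ large.

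For $2^l\ge R/(64\Lambda)$ the identity works. Let $r=2^l<R/(64\Lambda)$, suppose the $g_j$ are constructed for $j>l$, and put $g=g_{l+1}$. Summing \eqref{ind} gives $|g(0)|\le C(R^{1-\beta'}+\delta_k^{1/4}R)=o(R)$. Also $H(\bar v\circ g,r)\le\eps_l^2/4$.

For $1\le s\le\Lambda$, choose $j$ with $2sr\le2^j<4sr$. Then $|g-g_j|\le C(j-l)\eps_l\,sr$ on $B_{sr}$. So \eqref{tri} and \eqref{ind} give
\[
H(\bar v\circ g,sr)\le C\big(1+(j-l)^2\big)\eps_l^2\le K_0s\,\eps_l^2,
\]
with $K_0$ independent of $\Lambda$. Fix $K=K_0+1$.

Let $v$ be the partition of $B_{2\Lambda r}$ that Proposition \ref{mono}(ii) associates with $u_k\circ g$. Replacing $\bar v\circ g$ by $v$ changes the normalized heights above by at most $C_\Lambda r^{-\beta_0}$. By \eqref{upper}, $v(r\cdot)$ satisfies (a) of Proposition \ref{flat} with error $C_\Lambda(r^{-\beta_0}+\delta_k)$. Both errors are at most $C_\Lambda\eps_l^4$, and $\eps_l$ is as small as we wish. So Proposition \ref{flat} applies to $v(r\cdot)$ with $\eps=\eps_l$, and gives a motion $g'$. Set $g_l(x)=g(rg'(x/r))$. Returning from $v$ to $\bar v\circ g$ costs another $C_\Lambda\eps_l^4$ in height, and \eqref{ind} follows.

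\medskip\noindent\underline{Step 3} (The entire minimizer).
The motions depend on $k$, and $y_k:=g_{l_0}(0)=o(R_k)$. By Lemma \ref{basic}, a subsequence of $u_k\circ g_{l_0}$ converges locally uniformly to an entire minimizer $\tilde u$. We may also assume that $g_{l_0}^{-1}g_l\to\tilde g_l$ for every $l$. Lemma \ref{basic}(ii) gives $\int_{B_r}d(u_k\circ g_l,A)\le Cr^{n-1/2}$ for $r=2^l$. With \eqref{tri} and \eqref{ind} this yields, in the limit,
\[
\int_{B_r}|\tilde u\circ\tilde g_l-u_0|\le Cr^{n-\beta'},\qquad|\tilde g_l(x)-\tilde g_{l+1}(x)|\le C_1r^{-\beta'}(r+|x|).
\]
So the linear parts of $\tilde g_l$ converge to an orthogonal map $Q$, and $|\tilde g_l(x)-Qx|\le Cr^{1-\beta'}$ on $B_r$. The minimizer $u=\tilde u\circ Q$ therefore satisfies \eqref{rate} with exponent $\beta'$.

\medskip\noindent\underline{Step 4} (The dead cores).
Let $x\in D_i$ and $d=d(x,\partial D_i)\le|x|$. By Step 3, $|B_d(x)\setminus O_i|\le C(1+|x|)^{n-\beta'}$. This is at most $\eta d^n$ if $d\ge C(1+|x|)^{1-\beta'/n}$. Lemma \ref{dead} gives \eqref{core} with $\beta=\beta'/n$. Part 1 is proved.

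\medskip\noindent\underline{Step 5} (The converse).
Let $u$ and $(D_i)$ be as in part 2, and let $\nu_{ij}$ be the unit normal of the face between $D_i$ and $D_j$ pointing into $D_i$. By Lemma \ref{limit}(iii), the fan is stationary for $\cP$ under compactly supported piecewise affine deformations. Any three of its cones share a face of codimension two. There the conormals, weighted by the tensions, must sum to zero. Rotating by a right angle gives
\[
\sigma_{ij}\nu_{ij}+\sigma_{jl}\nu_{jl}+\sigma_{li}\nu_{li}=0 .
\]
Put $p_1=0$ and $p_i=\sigma_{i1}\nu_{i1}$. Then $p_i-p_j=\sigma_{ij}\nu_{ij}$. The $\nu_{i1}$ are the normals of the simplicial cone $D_1$, hence linearly independent. So (H3) and \eqref{fan} hold.

By Proposition \ref{mono}(i) and Lemma \ref{limit}(iii), $r^{1-n}J(u,B_r)\to\Theta$ as $r\to\infty$. Apply Steps 2--4 with $u_k=u$. We claim that $y_k$ is bounded. If $|y_k|\to\infty$, choose $l=l(k)$ with $|y_k|/2^l\in(\delta/2,\delta]$, for a small fixed $\delta$. Then $\eps_l\to0$ and $|g_l(0)-y_k|=o(2^l)$. So $u(g_l(2^l\cdot))\to u_0$ in $L^1(B_1)$, and along a subsequence $2^{-l}g_l^{-1}(0)\to y$ with $\delta/2\le|y|\le\delta$. By Lemma \ref{limit}(iii) and the strict inequality in \eqref{dens},
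\[
2^{l(1-n)}J(u,B_{2^{l-1}})\to\mu(B_{1/2}(y))<\Theta\,2^{1-n},
\]
a contradiction.

Thus the minimizer found in Step 3 is $u$ composed with a rigid motion. Since $u_0$ is a blow-down of $u$, the linear part of this motion leaves $u_0$ invariant. Hence $u$ itself satisfies \eqref{rate}, and then \eqref{core} by Step 4. \qed

\subsection{Proof of Theorem \ref{T2}}

\underline{Step 1} (An obstacle problem).
Let $\psi=\max_i(a_i\cdot x+c_i)$. Let $\mathcal S$ be the class of continuous $f\ge\psi$ with $\Delta f\le\sqrt2$ in distributions, and put $\phi=\inf\mathcal S$. We first show that $\mathcal S$ is not empty and
\begin{equation}\label{height}
0\le\phi-\psi\le\frac{nR_A^2}{2\sqrt2}.
\end{equation}
After subtracting a linear function we may assume that $\psi$ is $R_A$-Lipschitz. With $\lambda=n/\sqrt2$, the function
\[
f(x)=\inf_y\Big(\psi(y)+\frac{|x-y|^2}{2\lambda}\Big)+\frac{\lambda R_A^2}{2}
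\]
satisfies $D^2f\le I/\lambda$ and $\psi\le f\le\psi+\lambda R_A^2/2$. This proves \eqref{height}.

If $f\in\mathcal S$, then $f(\cdot+y)+\max_i(-a_i\cdot y)\in\mathcal S$. Hence $\phi$ is Lipschitz, with $\nabla\phi\in\operatorname{conv}A$. A continuous infimum of supersolutions is a supersolution, so $\phi\in\mathcal S$. Since $\psi$ is convex, $\frac12(\phi(\cdot+y)+\phi(\cdot-y))\in\mathcal S$, so $\phi$ is convex. Consequently $0\le D^2\phi\le\sqrt2\,I$, and $u=\nabla\phi$ is Lipschitz. Perron's replacement in small balls gives $\Delta\phi=\sqrt2$ in $\{\phi>\psi\}$.

Where $\phi=\psi=a_i\cdot x+c_i$, we have $u=a_i$. Also $\nabla u=0$ a.e.\ on $\{u\in A\}$. Therefore
\begin{equation}\label{bps}
\dv u=\sqrt2\,W(u),\qquad\curl u=0\qquad\text{a.e.}
\end{equation}

\noindent\underline{Step 2} (Minimality).
For any $w\in W^{1,2}_{loc}(\R^n;\R^n)$ we have $W(w)\in\{0,1\}$, and $\dv w=0$ a.e.\ where $W(w)=0$. Hence, a.e.,
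\[
e(w)=\tfrac12\big(\dv w-\sqrt2\,W(w)\big)^2+\tfrac14|\curl w|^2+\sqrt2\dv w+\tfrac12\big(\operatorname{tr}[(\nabla w)^2]-(\dv w)^2\big).
\]
The last two terms are null Lagrangians, so their integrals over $\Omega$ do not change when an element of $W^{1,2}_0(\Omega)$ is added to $w$. By \eqref{bps} the first two terms vanish for $u$. So $u$ is a minimizer.

\medskip\noindent\underline{Step 3} (Dead cores and symmetry).
Suppose $B_d(x_0)\subset D_i$ and $\phi(x_0)>\psi(x_0)$. The function $\phi-\psi-|x-x_0|^2/(\sqrt2\,n)$ is harmonic in $B_d(x_0)\cap\{\phi>\psi\}$, positive at $x_0$, and nonpositive where $\phi=\psi$. So it is positive somewhere on $\partial B_d(x_0)$, and \eqref{height} gives $d<d_0$. This proves part 1.

For $c_i=-K|a_i|^2$, the $D_i$ are the Voronoi cells of the points $2Ka_i$. Each contains a ball of radius $K\min_{j\ne l}|a_j-a_l|$, which gives part 2.

In part 3, $\psi$ and $\mathcal S$ are $G$-invariant. So $\phi$ is invariant and $u$ is equivariant. If $\xi$ is the normal of a mirror, $\phi$ is convex and even along $\xi$, so $\xi\cdot u(x)\ge0$ when $\xi\cdot x\ge0$. Hence $u(\overline F)\subset\overline F$. Finally, $\overline{D_1}$ is the union of the sets $g\overline F$ with $ga_1=a_1$, so $u(\overline{D_1})\subset\overline{D_1}$. \qed

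\appendix
\section{The Spectral Gap}

We prove Proposition \ref{gap}. Repeated indices $a,b,c,d$ are summed unless stated otherwise. The adjoint of $\partial_a$ in $L^2(\gamma\,dx)$ is $\delta_a=x_a-\partial_a$. For an antisymmetric matrix field $\sA$, put $(\delta\sA)_b=\delta_a\sA_{ab}$. Let $d$ denote the exterior derivative of such a field, regarded as a $2$-form.

Let $\varrho_\eps$ be a radial mollifier supported in $B_\eps$, and set
\[
\sM=DT*\varrho_\eps+\eps I,\qquad\mathcal M\sA=\sM\sA+\sA\sM,\qquad\|\sA\|_\sM^2=\int\sM_{bc}\sA_{ab}\sA_{ac}\,\gamma=\tfrac12\int(\mathcal M\sA)_{ab}\sA_{ab}\,\gamma .
\]
The matrix $\sM$ is smooth, bounded, uniformly positive, and a Hessian. So $\partial_a\sM_{bc}$ is symmetric in all three indices. Let $\Omega_{ij}$ consist of the points $z+t\nu_{ij}$ with $z\in\Sigma_{ij}$, $d(z,\partial\Sigma_{ij})>C\eps$ and $|t|<\eps$. There
\[
\sM=\sigma_{ij}\lambda_\eps(t)\,\nu_{ij}\otimes\nu_{ij}+\eps I,
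\]
where $\lambda_\eps$ is the one-dimensional marginal of $\varrho_\eps$. Put
\[
\mathcal R(\sA)=\sum_{i<j}\int_{\Omega_{ij}}\sigma_{ij}\lambda_\eps\,|\nabla_z(\sA\nu_{ij})|^2\gamma .
\]

\noindent\underline{Step 1} (A Bochner inequality). We show that for $\sA\in C_c^\infty$,
\begin{equation}\label{boch}
\|\sA\|_\sM^2+\mathcal R(\sA)\le\int\delta\sA\cdot\sM\,\delta\sA\,\gamma+C_\eps\int|d(\mathcal M\sA)|^2\gamma .
\end{equation}
Integrate by parts twice, using $\partial_a\delta_d\sA_{dc}=\sA_{ac}+\delta_d\partial_a\sA_{dc}$. The derivatives of $\sM$ drop out, since they are symmetric and $\sA$ is antisymmetric. We obtain
\[
\int\delta\sA\cdot\sM\,\delta\sA\,\gamma=\|\sA\|_\sM^2+\int\sM_{bc}\,\partial_d\sA_{ab}\,\partial_a\sA_{dc}\,\gamma .
\]
At a given point, diagonalize $\sM$, with eigenvalues $m_b>0$. The last integrand is $\sum_{a,b}m_b(\partial_a\sA_{ab})^2$ plus one term $-2q(\xi)$ for each triple of distinct indices. For the triple $1,2,3$,
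\[
\xi=(\partial_1\sA_{23},\partial_2\sA_{31},\partial_3\sA_{12}),\qquad q(\xi)=m_1\xi_2\xi_3+m_2\xi_3\xi_1+m_3\xi_1\xi_2 .
\]
The derivatives of $\sM$ also cancel in $d(\mathcal M\sA)$, whose corresponding component is
\[
\kappa=(m_2+m_3)\xi_1+(m_3+m_1)\xi_2+(m_1+m_2)\xi_3 .
\]
The polynomial $q(\xi-s(1,1,1))=q(\xi)-\kappa s+(m_1+m_2+m_3)s^2$ is nonpositive when $s$ is the median of the $\xi_a$. So its discriminant is nonnegative, and $-2q(\xi)\ge-C_\eps\kappa^2$.

In $\Omega_{ij}$, consider a triple whose third direction is $\nu_{ij}$. Then $m_1=m_2=\eps$, and
\[
-2q(\xi)=m_3(\xi_1^2+\xi_2^2)+\eps(\xi_1+\xi_2)^2-\kappa(\xi_1+\xi_2)\ge m_3(\xi_1^2+\xi_2^2)-\frac{\kappa^2}{4\eps}.
\]
These terms and the diagonal ones together dominate the integrand of $\mathcal R$. This proves \eqref{boch}.

\medskip\noindent\underline{Step 2} (The inequality).
Suppose $h'\in L^2(\gamma\mu)$ is orthogonal to $\bn\cdot\delta\sA_0$ for all $\sA_0\in C_c^\infty$. Then $h'\bn\mu$ is curl-free. It is therefore the gradient of a function equal to a constant $c_i$ on each $D_i$. By affine independence, $c_i-c_j=(p_i-p_j)\cdot b$ for some $b$, that is, $h'=\bn\cdot b$. Our $h$ is orthogonal to these functions. Hence $\bn\cdot X_k\to h$ in $L^2(\gamma\mu)$ for some fields $X_k=\delta\sA_0^k$ with $\sA_0^k\in C_c^\infty$.

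Fix $k$ and $\eps$. Let $\sA$ be the projection of $\sA_0^k$, for $\|\cdot\|_\sM$, onto the closure of $\{\mathcal M^{-1}\curl Y:Y\in C_c^\infty\}$. Then $\delta\sA=X_k$ and $d(\mathcal M\sA)=0$. By cutting off and applying Friedrichs' lemma, we find $\sA_k\in C_c^\infty$ for which $\delta\sA_k-X_k$ and $d(\mathcal M\sA_k)$ are arbitrarily small in $L^2(\gamma\,dx)$.

Choose $\eps=\eps_k\to0$ fast enough, and then $\sA_k$. With $w_k=(h\bn\mu)*\varrho_{\eps}$, we obtain from \eqref{boch}
\begin{equation}\label{app}
\|\sA_k\|_\sM^2+\mathcal R(\sA_k)\le\|h\|^2+o(1),\qquad\int w_k\cdot\delta\sA_k\,\gamma\to\|h\|^2,
\end{equation}
and, in $L^2_{loc}$ of each open face,
\begin{equation}\label{app2}
\int\lambda_\eps(t)\,\nu_{ij}\cdot\delta\sA_k(z+t\nu_{ij})\,dt\to h(z).
\end{equation}
By \eqref{curl} and the Cauchy--Schwarz inequality,
\begin{align*}
\int w_k\cdot\delta\sA_k\,\gamma&=\iint\varrho_\eps(x-y)\,V(y)\cdot\sA_k(x)\bn(y)\,\gamma(x)\,d\mu(y)\,dx\\
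&\le\Big(\int|V|^2(\gamma*\varrho_\eps)\,d\mu\Big)^{1/2}\|\sA_k\|_\sM .
\end{align*}
The first factor tends to $\|V\|$, by the polynomial growth. With \eqref{app} this gives $\|h\|\le\|V\|$.

\medskip\noindent\underline{Step 3} (The case of equality).
Let $\|h\|=\|V\|>0$. Then $\|\sA_k\|_\sM\to\|h\|$, so $\mathcal R(\sA_k)\to0$. On an open face, the tangent fields $b_k(z)=\int\lambda_\eps(t)\,\sA_k(z+t\nu_{ij})\nu_{ij}\,dt$ are bounded in $L^2_{loc}$, and their gradients tend to $0$ in $L^2_{loc}$. The left side of \eqref{app2} equals $z\cdot b_k-\dv b_k$. Hence $h$ is linear on each face. Write $h\bn=h_{ij}\nu_{ij}$ on $\Sigma_{ij}$, so that $h_{ji}=-h_{ij}$.

Consider the common boundary of $\Sigma_{ij},\Sigma_{jl},\Sigma_{li}$. The inner conormals of these faces are $\mathcal J\nu_{ij},\mathcal J\nu_{jl},\mathcal J\nu_{li}$, where $\mathcal J$ is a rotation by a right angle in the plane of the triangle $p_ip_jp_l$. In \eqref{curl} there is no term on this boundary. So there
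\begin{equation}\label{cocycle}
\sigma_{ij}h_{ij}+\sigma_{jl}h_{jl}+\sigma_{li}h_{li}=0,
\end{equation}
and on the faces the tangential part of $V$ is $\nabla_\Sigma h$. By Step 2, $\|\nabla_\Sigma h\|=\|h\|$.

Let $r_s=-\tau_s$, with $\tau_s$ as in Lemma \ref{lin}. The face $\Sigma_{ij}$ is generated by the $r_s$ with $s\ne i,j$, and the only linear relation among the $r_s$ is $\sum r_s=0$. By \eqref{cocycle}, there are vectors $Y_s$ with $\sigma_{ij}h_{ij}(r_s)=(p_i-p_j)\cdot Y_s$ for $i,j\ne s$. Adding a multiple of $r_s$ to $Y_s$ preserves this, so we can arrange $\sum Y_s=0$. The linear map $L$ with $Lr_s=Y_s$ then satisfies $h=\bn\cdot Lx$.

Let $Y\in C_c^\infty(\R^n;\R^n)$, and choose $b\in\R^n$ so that $\int\bn\,(\bn\cdot(Y+b))\gamma\,d\mu=0$. For every $s$, Step 2 applies to $h+s\,\bn\cdot(Y+b)$ paired with its tangential gradient, and equality holds at $s=0$. Therefore
\[
\int\nabla_\Sigma h\cdot\nabla_\Sigma(\bn\cdot Y)\,\gamma\,d\mu=\int h\,(\bn\cdot Y)\,\gamma\,d\mu .
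\]
Integrate by parts on the faces. Since $h$ is linear, only boundary terms remain. For each triangle they give $\sum(\nu_{ij}\cdot L\mathcal J\nu_{ij})(p_i-p_j)=0$, summed cyclically. So the three coefficients are equal.

The quadratic form $y\cdot L\mathcal Jy$ thus agrees with a multiple of $|y|^2$ in three distinct directions of the plane of the triangle, hence on the whole plane. The compression of $L$ to this plane is then a combination of $I$ and $\mathcal J$. So $\nu_{ij}\cdot L\nu_{ij}$ is the same for the edges of each triangle, and hence for all edges. It follows that $L=cI+\sB$ with $\sB$ antisymmetric. Since $\bn\cdot x=0$ on $\Sigma$, we conclude that $h=\bn\cdot\sB x$. \qed

\end{document}
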